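\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\def\real{\mathbb{R}}
\def\integer{\mathbb{Z}}
\def\proj{\mathbb{P}}
\def\leb{\operatorname{leb}}
\def\Dif{\operatorname{Diff}}
\def\GL{\operatorname{GL}}
\def\dist{\operatorname{dist}}
\def\dive{\operatorname{div}}
\def\supp{\operatorname{supp}}
\def\cC{\mathcal{C}}
\def\bv{\mathbf{v}}
\def\br{\mathbf{r}}
\def\pp{\mathsf{p}}
\def\one{\mathbf{1}}

\title[Spectral gap and positive exponents]{Positive exponents for conservative random products with a spectral gap}
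\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a nonlinear version of Furstenberg's criterion for positive Lyapunov exponents. Consider a random product of smooth volume preserving diffeomorphisms of a closed manifold with a spectral gap on $L^2$. On a surface, the top exponent is positive unless the diffeomorphisms are simultaneously conjugate to isometries of the round sphere or projective plane. In any dimension, it is positive unless the diffeomorphisms preserve a smooth Riemannian metric, or a differentiable field of finite unions of subspaces on an open set of full measure. The results are not perturbative and assume nothing about the group generated by the diffeomorphisms. They follow from a regularity theorem for measurable invariant sections.
\end{abstract}

\maketitle

\section{Introduction}

In 1963 Furstenberg showed that a random product of matrices of determinant one grows exponentially, unless the matrices preserve an inner product or a finite union of proper subspaces \cite{Fur}. His theorem applies to each given system, and its exceptions are easy to recognize. Non-zero exponents are the starting point of Pesin theory, so one would like such a criterion for random products of conservative diffeomorphisms.

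What survives of Furstenberg's argument is the invariance principle \cite{Led,AV}: if the exponents vanish, there is an invariant field of inner products or of finite unions of subspaces. But this field is only measurable, which by itself says little about the diffeomorphisms. The difficulty has been dealt with in three main ways.

The first is to destroy the field by a perturbation. Obata and Poletti \cite{OP} obtain a positive exponent on a set of positive area for a $C^1$-open and dense set of random products on a surface. Barrientos and Malicet \cite{BM} obtain a positive exponent in any dimension by a $C^r$-small perturbation of one generator, when the other generators act ergodically.

The second is to stay close to isometries. Dolgopyat and Krikorian \cite{DK} prove by a KAM scheme that a small perturbation of rotations generating a dense subgroup of $\mathrm{SO}(d+1)$ is conjugate to rotations, if its exponents vanish. DeWitt \cite{DeW} extends this to projective spaces.

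The third is to assume that the group has Kazhdan's property (T), as in the Zimmer program \cite{Z2,FM,BFH}. The recent preprint \cite{T} proves that if such a group preserves a measurable metric then it preserves a smooth one, and deduces that its area preserving actions on surfaces are isometric.

Here we make no perturbation, we allow the maps to be far from isometries, and the group may be free. Our hypothesis is that the random walk mixes exponentially on average. The setting is the following.

Let $M$ be a closed connected manifold of dimension $d\geq 2$, and let $\leb$ be a probability measure given by a smooth positive density. Take $f_1,\dots,f_k\in\Dif^\infty_{\leb}(M)$ and compose them at random, choosing $f_i$ with probability $p_i>0$ independently at each step. We say that $f_1,\dots,f_k$ have a \emph{spectral gap} if there is $\kappa>0$ such that
\begin{equation}\label{eq.gap}
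\sum_{i=1}^k\|\varphi\circ f_i-\varphi\|_2^2\geq\kappa\|\varphi\|_2^2\quad\text{for all }\varphi\in L^2(\leb)\text{ with zero mean}.
\end{equation}
This implies that $\leb$ is ergodic, so the top Lyapunov exponent
\[
\lambda^+=\lim_{n\to\infty}\frac1n\log\|D(f_{\omega_n}\circ\dots\circ f_{\omega_1})(x)\|
\]
is almost surely constant. Since the volume is preserved, either $\lambda^+>0$ or all the exponents vanish.

\begin{ltheorem}\label{thm.A}
Let $S$ be a closed connected surface and let $f_1,\dots,f_k\in\Dif^\infty_{\leb}(S)$ have a spectral gap. Then either $\lambda^+>0$, or $S$ is the sphere or the projective plane and one smooth diffeomorphism conjugates all the $f_i$ to isometries of the round metric.
\end{ltheorem}

The exception occurs: rotations with algebraic entries that generate a dense subgroup of $\mathrm{SO}(3)$ have a spectral gap \cite{BG}. Thus a spectral gap does not by itself force any stretching, in contrast with exponential mixing of a single diffeomorphism \cite{DKRH}. DeWitt and Dolgopyat \cite{DD} derive spectral gaps from expansion on average. Theorem~\ref{thm.A} goes in the opposite direction.

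In higher dimension Furstenberg's second exception appears. A \emph{web} on $U\subset M$ assigns to each $x\in U$ a set of $l$ distinct $j$-dimensional subspaces of $T_xM$, for some fixed $l\geq1$ and $0<j<d$. It is $C^r$ if it is locally given by $l$ plane fields of class $C^r$.

\begin{ltheorem}\label{thm.B}
Let $f_1,\dots,f_k\in\Dif^\infty_{\leb}(M)$ have a spectral gap. Then at least one of the following holds:
\begin{enumerate}
\item $\lambda^+>0$;
\item the $f_i$ preserve a smooth Riemannian metric on $M$, whose isometry group is transitive;
\item for every $r<\infty$, the $f_i$ preserve a $C^r$ web on an invariant open set of full measure.
\end{enumerate}
Moreover, (2) holds whenever the $f_i$ preserve a measurable Riemannian metric.
\end{ltheorem}

\begin{remark}
Alternative (3) is needed already for $d=3$. Let an isometry $x\mapsto\theta x+b$ of $\real^3$ act on $S^2\times\real/\integer$ by $(\xi,t)\mapsto(\theta\xi,t+\langle\theta\xi,b\rangle)$. Take finitely many isometries without a common fixed point, whose linear parts are algebraic and generate a dense subgroup of $\mathrm{SO}(3)$. The estimate of Lindenstrauss and Varj\'u \cite{LV}, applied to each non-zero Fourier mode in $t$, gives a spectral gap. The derivatives are unbounded and grow at most linearly, so (1) and (2) both fail.
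\end{remark}

One more spectral assumption removes the third alternative.

\begin{ltheorem}\label{thm.C}
Let $f_1,\dots,f_k\in\Dif^\infty_{\leb}(M)$ act ergodically. Suppose that the maps $f_i\times f_i$ satisfy the inequality in \eqref{eq.gap} for all $\varphi\in L^2(M\times M)$ orthogonal to the invariant functions. Then either $\lambda^+>0$ or the $f_i$ preserve a smooth Riemannian metric.
\end{ltheorem}

These spectral hypotheses are automatic for ergodic actions of groups with property (T), and for those groups Theorems~\ref{thm.A} and~\ref{thm.C} also follow from \cite{T}. The three theorems rest on the following regularity result.

\begin{ltheorem}\label{thm.D}
Let $f_1,\dots,f_k\in\Dif^\infty_{\leb}(M)$ have a spectral gap, with $\lambda^+=0$. Let $Y\to M$ be a smooth bundle whose fiber is a closed manifold, and lift the $f_i$ to smooth bundle automorphisms. Let $u$ be a measurable invariant section along which the Lyapunov exponents in the fiber direction vanish. Then, for every $r<\infty$, the section $u$ agrees almost everywhere with a $C^r$ section defined on an invariant open set of full measure.
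\end{ltheorem}

The main tool is a compactness principle, Proposition~\ref{p.compact}. In $n$ steps the walk spreads over exponentially many places, while the derivative takes only subexponentially many values, up to a small error. So an object transported by the derivative cannot oscillate rapidly. In Section~\ref{s.most} we apply this to magnified pictures of $u$, and find that $u$ is very close to an affine map at most points and every small scale. In Section~\ref{s.all} we use the spectral gap again to pass from most points to all the points of a ball. For Theorem~\ref{thm.A} we must also exclude invariant foliations, and we do this by applying the same principle to the close returns of their leaves.

\section{Preliminaries and precise statements}\label{s.prelim}

\subsection{Spectral gap}
We will need non-compact manifolds. Let $X$ be a smooth $d$-manifold, not necessarily compact or connected, and let $\nu$ be a probability measure on $X$ given by a smooth positive density. Let the free group $\Gamma$ on $k$ generators act on $X$ through smooth diffeomorphisms $f_1,\dots,f_k$ that preserve $\nu$. \emph{We always assume that they have a spectral gap.} In particular $\nu$ is ergodic.

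We use the lazy walk $\mu=\frac12\delta_{\mathrm{id}}+\frac12\sum p_i\delta_{f_i}$, whose exponents are half those of the original one. We write $\mu^n$ for its convolution powers. For unitary operators $U_i$ and $P=\frac12I+\frac12\sum p_iU_i$, convexity and the parallelogram law give
\begin{equation}\label{eq.lazy}
\|P\varphi\|^2\leq\|\varphi\|^2-\frac14\sum_ip_i\|U_i\varphi-\varphi\|^2.
\end{equation}
Taking $U_i\varphi=\varphi\circ f_i$, we find $\beta>0$ such that, for every measurable $B\subset X$,
\begin{equation}\label{eq.mix}
\|P^n\one_B-\nu(B)\|_2\leq e^{-\beta n},\qquad\text{where }P^n\one_B(x)=\mu^n\{\gamma:\gamma x\in B\}.
\end{equation}

\subsection{Subexponential cocycles and a $C^1$ form of Theorem \ref{thm.D}}
For an invertible matrix put $|A|=\max(\|A\|,\|A^{-1}\|)$.

\begin{definition}
A measurable cocycle $A:\Gamma\times X\to\GL_m(\real)$ is \emph{subexponential} if, for every $\epsilon>0$,
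\[
(\mu^n\times\nu)\{(\gamma,x):|A(\gamma,x)|>e^{\epsilon n}\}\to0\quad\text{as }n\to\infty.
\]
\end{definition}

Since $x$ and $\gamma x$ both have law $\nu$, this property is not affected by a measurable change of frames. A cocycle that is bounded on the generators and has zero exponents is subexponential.

\begin{theorem}\label{t.C1}
Let $Y\to X$ be a $C^2$ fiber bundle, and lift the $f_i$ to $C^2$ bundle automorphisms. Let $u$ be a measurable invariant section. Suppose that the derivative cocycle on $TX$ and the derivative in the fiber direction along $u$ are subexponential. Then $u$ agrees almost everywhere with a $C^1$ section on an invariant open set of full measure.
\end{theorem}

Here the fiber need not be compact. The proof is postponed to Sections~\ref{s.most} and~\ref{s.all}. It uses only this section and Proposition~\ref{p.compact}.

\subsection{Young measures}
We recall some standard facts, see \cite{Val}. Let $q_j$ be measurable maps from a standard finite measure space to a compact metric space. Along a subsequence there are probability measures $\zeta_x$, forming the \emph{Young measure}, such that
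\[
\int\varphi(x,q_j(x))\,dx\to\iint\varphi(x,t)\,d\zeta_x(t)\,dx
\]
for every bounded $\varphi$ that is measurable in $x$ and continuous in $t$. This subsequence converges in measure if and only if almost every $\zeta_x$ is a Dirac mass. The same holds for maps to a Euclidean space that are \emph{tight}, meaning that the measure of $\{|q_j|>R\}$ tends to $0$ as $R\to\infty$, uniformly in $j$.

\section{Compactness and the invariance principle}

\subsection{Almost invariant maps do not oscillate}
The use of many independent copies in the next proof is in the spirit of Connes and Weiss \cite{CW}.

\begin{proposition}\label{p.compact}
Let a closed subgroup $H$ of $\GL_m(\real)$ act continuously on a compact metric space $\cC$, and let $A$ be a subexponential cocycle with values in $H$. Let $q_j:X\to\cC$ be measurable maps such that, for every $\gamma\in\Gamma$,
\begin{equation}\label{eq.almost}
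\dist\big(q_j(\gamma x),A(\gamma,x)q_j(x)\big)\to0\quad\text{in measure}.
\end{equation}
Then a subsequence of $(q_j)$ converges in measure. Its limit satisfies $q(\gamma x)=A(\gamma,x)q(x)$ almost everywhere.
\end{proposition}

\begin{proof}
Pass to a subsequence with a Young measure $\zeta_x$. By \eqref{eq.almost} we have $\zeta_{\gamma x}=A(\gamma,x)_*\zeta_x$. By ergodicity, it is enough to get a contradiction when almost no $\zeta_x$ is a Dirac mass. In that case there are $\delta>0$ and a set $B$ with $\nu(B)\geq0.9$ such that, for $x\in B$, every closed ball of radius $4\delta$ has $\zeta_x$-measure at most $1-\delta$.

Fix a finite $\delta$-dense set $Z\subset\cC$, and a neighborhood $W$ of the identity of $H$ whose elements move every point of $\cC$ by at most $\delta$. Let $n$ be large and put $N=\lfloor\beta n/\log\#Z\rfloor$. Give $\cC^N$ the maximum metric and the diagonal action. Consider
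\[
Q=(q_{j_1},\dots,q_{j_N}),\qquad B_z=\{x\in B:\dist(Q(x),z)\leq3\delta\}\quad(z\in Z^N).
\]
Let $j_N\to\infty$, then $j_{N-1}\to\infty$, and so on. The image of $\nu|_B$ under $Q$ then tends to $\int_B\zeta_x^{\otimes N}d\nu(x)$. So we can choose the indices in such a way that $\nu(B_z)\leq2(1-\delta)^N$ for all $z$ and that, outside a set of measure $1/n$,
\begin{equation}\label{eq.Q}
\dist\big(Q(\gamma x),A(\gamma,x)Q(x)\big)\leq\delta\quad\text{for all }\gamma\in\supp\mu^n.
\end{equation}
By \eqref{eq.mix} we have $\sum_z\|P^n\one_{B_z}-\nu(B_z)\|_2^2\leq(\#Z)^Ne^{-2\beta n}\leq e^{-\beta n}$. Hence, outside a set of measure $e^{-\beta n/2}$,
\begin{equation}\label{eq.small}
\max_zP^n\one_{B_z}(x)\leq2(1-\delta)^N+e^{-\beta n/4}\leq e^{-\alpha n},
\end{equation}
where $\alpha>0$ does not depend on $n$.

Put $\epsilon=\alpha/(4m^2)$. For large $n$ there is a point $x$ satisfying \eqref{eq.Q} and \eqref{eq.small} for which
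\[
\mu^n\{\gamma:\gamma x\in B,\ |A(\gamma,x)|\leq e^{\epsilon n}\}\geq1/2.
\]
The set $\{h\in H:|h|\leq e^{\epsilon n}\}$ is covered by at most $Ce^{2m^2\epsilon n}$ translates $Wh$. To see this, take a net in it whose mesh, in the matrix norm, is a small multiple of $e^{-\epsilon n}$. If $A(\gamma,x)\in Wh$, then $Q(\gamma x)$ is within $2\delta$ of $hQ(x)$. If also $\gamma x\in B$, then $\gamma x\in B_z$ for some $z$ that depends only on $h$ and $x$. Therefore $1/2\leq Ce^{\alpha n/2}e^{-\alpha n}$, which is false for large $n$.
\end{proof}

\begin{corollary}\label{c.twist}
Let $A$ be a measurable cocycle with values in $\mathrm U(m)$. Let $\psi_j\in L^2(X,\mathbb C^m)$ be unit vectors with $\|\psi_j\circ f_i-A(f_i,\cdot)\psi_j\|_2\to0$ for each $i$. Then a subsequence of $(\psi_j)$ converges in $L^2$, and its limit has modulus one almost everywhere.
\end{corollary}

\begin{proof}
The functions $|\psi_j|$ are almost invariant, so they tend to $1$ in $L^2$ by \eqref{eq.gap}. Apply Proposition~\ref{p.compact} to the maps $\psi_j/|\psi_j|$, with values in the unit sphere.
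\end{proof}

\subsection{The invariance principle}
In this subsection $X=M$. If $\lambda^+=0$, then by Ledrappier's theorem \cite{Led} (see also \cite[Section 3]{BM}) there is a measurable family of probability measures $m_x$ on $\proj(T_xM)$ such that
\begin{equation}\label{eq.ip}
Df_i(x)_*m_x=m_{f_i(x)}\quad\text{for all $i$ and almost every }x.
\end{equation}
The next lemma is a classical consequence, compare \cite[Section 3.2]{Z1}.

\begin{lemma}\label{l.furst}
Suppose that \eqref{eq.ip} holds. If almost every $m_x$ gives zero mass to all proper subspaces, there is a measurable invariant Riemannian metric. Otherwise there is a measurable invariant web.
\end{lemma}

\begin{proof}
In the first case consider the function $g\mapsto\int\log\big(g(v,v)/\|v\|^2\big)\,dm_x(v)$ on the symmetric space of inner products on $T_xM$ with the given volume. It is proper and strictly convex along geodesics. Its unique minimum point does not depend on the auxiliary norm, so it defines an invariant metric. In the second case take the subspaces of least dimension that have positive mass, and keep those of largest mass. There are finitely many of them, and their number and dimension are constant by ergodicity.
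\end{proof}

\section{The proof of Theorem \ref{thm.A}}

In this section we assume Theorems~\ref{thm.B} and~\ref{t.C1}, whose proofs do not depend on it. Suppose that $\lambda^+=0$.

In case (2) of Theorem~\ref{thm.B} the invariant metric has constant curvature. The curvature is not negative, because the isometry group is infinite. It is not zero, because the isometry group would then be virtually abelian, and an amenable group never has a spectral gap on a non-atomic space. So the curvature is positive, as required.

It remains to exclude case (3). Suppose that there is an invariant $C^5$ web on an invariant open set $U$ of full measure.

\subsection{The invariant foliation}
The pairs formed by an oriented line of the web at $x$ and an orientation of $T_xS$ make up a finite cover of $U$, on which $\Gamma$ acts. Let $X$ be one of its finitely many ergodic components, with normalized area form $\omega$ and measure $\nu$.

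Functions on the cover are sections of a flat Euclidean vector bundle over $U$. Theorem~\ref{t.C1}, applied to $\one_X$, shows that we may take $X$ open. The action on $X$ has a spectral gap: otherwise Corollary~\ref{c.twist} would give a non-zero invariant function on $X$ with zero mean. Thus the results of Section~\ref{s.prelim}, Proposition~\ref{p.compact} and Corollary~\ref{c.twist} apply to $X$.

On $X$ there is an invariant oriented foliation by curves. Let $v_0$ be its unit tangent field, for a metric coming from $S$, and put
\[
c(\gamma,z)=\log\|D\gamma(z)v_0(z)\|.
\]
The function $c(\gamma,\cdot)$ is bounded for each $\gamma$. The derivative cocycle and the cocycle $e^c$ are subexponential.

The following observation goes back to Jones and Schmidt \cite{JS}.

\begin{lemma}\label{l.affine}
Let $\Lambda$ be a countable group of affine maps of $\real$. There is no measurable function $y:X\to\real$ with absolutely continuous law such that $y(\gamma z)\in\Lambda\, y(z)$ for all $\gamma$ and almost every $z$.
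\end{lemma}

\begin{proof}
The group $\Lambda$ is solvable. By \cite{CFW} its orbit relation is, up to a null set, an increasing union of measurable equivalence relations $R_n$ with finite classes. Choose $R_n$-invariant sets $B_n$ with $y_*\nu(B_n)=1/2$. The sets $y^{-1}(B_n)$ are almost invariant, contradicting \eqref{eq.gap}.
\end{proof}

\begin{lemma}\label{l.noeigen}
If $\xi\neq0$, there is no measurable $\psi:X\to S^1$ with $\psi(\gamma z)=e^{i\xi c(\gamma,z)}\psi(z)$. Also, there is no measurable invariant vector field of the form $e^bv_0$.
\end{lemma}

\begin{proof}
We begin with the second claim. Suppose that $v=e^bv_0$ is invariant. Apply Theorem~\ref{t.C1} to $X\times\real$ with the action $(z,t)\mapsto(\gamma z,t+c(\gamma,z))$. It shows that $v$ is $C^1$ on an invariant open set of full measure. The divergence of $v$ is an invariant function, so it is constant. The forward lifetime of the flow of $v$ in this open set is also invariant, hence almost everywhere constant. Since it decreases along the flow, it must be infinite. The same holds for the backward lifetime. The flow therefore multiplies the total area by $e^{t\dive v}$ for all real $t$, and so $\dive v=0$.

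It follows that $\iota_v\omega$ is a closed non-vanishing invariant $1$-form. Cut $X$ into countably many pieces, and on each piece let $y$ be a local primitive of this form. Then $y(\gamma z)-y(z)$ takes countably many values, contradicting Lemma~\ref{l.affine}.

Now suppose that $\psi$ exists. By Theorem~\ref{t.C1} it is $C^1$ on an invariant open set of full measure. Write locally $\psi=e^{i\xi b}$ and $v=e^bv_0$. The field $v$ is well defined and invariant up to locally constant positive factors. If $\dive v\neq0$ on a set of positive measure, then this holds almost everywhere, and $v/|\dive v|$ contradicts the second claim. If $\dive v=0$, the local primitives of $\iota_v\omega$ are well defined and invariant up to locally constant affine maps. This contradicts Lemma~\ref{l.affine} again.
\end{proof}

\begin{lemma}\label{l.skew}
The action $(z,t)\mapsto(\gamma z,t+c(\gamma,z))$ on $X\times\real$ is ergodic.
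\end{lemma}

\begin{proof}
Let $\tilde P$ be the averaging operator of this action with respect to $\mu$. The Fourier transform in $t$ turns it into the operators $P_\xi\varphi=\sum_\gamma\mu(\gamma)e^{i\xi c(\gamma,\cdot)}\varphi\circ\gamma$ on $L^2(X)$, which depend continuously on $\xi$ in norm. By \eqref{eq.lazy}, Corollary~\ref{c.twist} and Lemma~\ref{l.noeigen}, we have $\|P_\xi\|<1$ for $\xi\neq0$.

Let $F$ be a bounded invariant function. Let $g$ be a Schwartz function on $\real$ whose Fourier transform has compact support not containing $0$, and let $*$ denote convolution in $t$. Put $F_n=F\one_{\{|t|\leq n^2\}}$. Then
\[
F*g=\tilde P^n(F_n*g)+\tilde P^n((F-F_n)*g).
\]
The first term is exponentially small in $L^2$. The second tends to $0$ uniformly for bounded $t$, because $n$ steps change $t$ by $O(n)$. So $F*g=0$ for all such $g$. A bounded function of $t$ whose Fourier transform is supported at the origin is constant. Thus $F$ depends only on $z$, and it is constant by ergodicity.
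\end{proof}

\subsection{Returns of the leaves}
We use flow boxes with coordinates $(x,y)$ in which $\omega=dx\wedge dy$ and the leaves are directed by $\partial_x$. In such coordinates, the changes of chart and the elements of $\Gamma$ are locally of the form
\begin{equation}\label{eq.box}
(x,y)\mapsto\big(x/h'(y)+g(y),\,h(y)\big),\qquad h'>0.
\end{equation}
Hence the leaves carry an invariant affine structure. Cover $X$, up to a null set, by countably many disjoint open rectangles in flow boxes. For $z$ in one of them, let $\sigma_z$ be the maximal affine parametrization of its leaf with $\sigma_z(0)=z$ and $\dot\sigma_z(0)=\partial_x$.

For almost every $z$ the curve $\sigma_z$ is defined on all of $\real$. Indeed, otherwise its forward or backward lifetime $T(z)$ would be finite almost everywhere, and the field $T(z)\partial_x$ would contradict Lemma~\ref{l.noeigen}.

A \emph{return} of $z=(x,y)$ is a triple $\br=(s,t,\ell)$ with $s\neq0$ such that
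\[
\sigma_z(s)=(x,y+t)\ \text{ lies in the rectangle of $z$},\qquad\dot\sigma_z(s)=e^{-\ell}\partial_x.
\]
We call $\sigma_z(s)$ its \emph{endpoint}. By \eqref{eq.box}, the holonomy along this piece of leaf has derivative $e^\ell$. Reparametrizing the leaf gives two rules.
\begin{enumerate}
\item[(R1)] Let $\br$ be a return of $z$, and let $\br'\neq\br$ be another return of $z$ or the triple $0$. Then the endpoint of $\br$ has the return
\[
\br^{-1}\br':=(e^{-\ell}(s'-s),\,t'-t,\,\ell'-\ell).
\]
\item[(R2)] If $z\neq z'$ have returns $\br$ and $\br'$ with the same endpoint, then $z$ has the return $(s-e^{\ell-\ell'}s',\,t-t',\,\ell-\ell')$.
\end{enumerate}

\begin{lemma}\label{l.rec}
Almost every point has returns with $|t|$ and $|\ell|$ arbitrarily small.
\end{lemma}

\begin{proof}
Let $I$ be a vertical segment of a rectangle, and let $W\subset I$ have positive length. If no leaf starting in $W$ came back to $W$, the map $(z,s)\mapsto\sigma_z(s)$ would be injective and area preserving on almost all of $W\times(0,\infty)$. This is impossible, since $X$ has finite area. The same holds in negative time. So the first return map $T$ of $I$ is an invertible, non-singular and conservative transformation. By Maharam's theorem \cite{Mah}, the skew product $(y,\ell)\mapsto(Ty,\ell+\log T'(y))$ over such a transformation is conservative. Hence almost all of its points are recurrent.
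\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm.A}]
Let $\tau_j(z)$ be the infimum of $|s|$ over the returns of $z$ with $|t|<1/j$ and $|\ell|<1$. It is positive, finite by Lemma~\ref{l.rec}, and non-decreasing in $j$. Let $T_j$ be a median of $\tau_j$. These numbers are bounded away from $0$. Define $q_j(z)\subset\real^3$ as the closure of the set of \emph{rescaled returns} $(s/T_j,\,jt,\,\ell)$ of $z$.

Let $\cC$ be the compact space of closed subsets of $\real^3$, with the Fell topology (Hausdorff convergence on bounded sets). The group $\real$ acts on it through the maps $a_r(s,t,\ell)=(e^rs,e^{-r}t,\ell)$. Write $\gamma$ near $z$ in the form \eqref{eq.box} and put $\hat c(\gamma,z)=-\log h'(y)$. This cocycle is cohomologous to $c$. The map $\gamma$ sends a return $(s,t,\ell)$ of $z$, with $t$ small and $\ell$ bounded, to a return
\[
\big(e^{\hat c}s+O(t),\ e^{-\hat c}t+O(t^2),\ \ell+O(t)\big)
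\]
of $\gamma z$. The same applies to $\gamma^{-1}$. Hence $\dist(q_j(\gamma z),a_{\hat c(\gamma,z)}q_j(z))\to0$ almost everywhere.

By Proposition~\ref{p.compact} we may assume that $q_j\to q$ in measure. The map $(z,r)\mapsto a_{-r}q(z)$ is invariant under the skew product defined by $\hat c$. So, by Lemma~\ref{l.skew}, $q(z)$ is almost everywhere equal to one closed set $q$, and $a_rq=q$ for all $r$. By the choice of $T_j$,
\begin{equation}\label{eq.cube}
q\cap(-1,1)^3=\emptyset\qquad\text{and}\qquad q\cap[-1,1]^3\neq\emptyset.
\end{equation}
Indeed, each condition is closed in $\cC$ and holds for $q_j$ on a set of measure at least $1/2$.

Choose sets $G_j$ with $\nu(G_j)\to1$ on which $q_j\to q$ uniformly. Fix $\br=(s,t,\ell)\in q$. For $z\in G_j$ choose measurably a return whose rescaling tends to $\br$ uniformly, and let $\Theta_j(z)$ be its endpoint. By (R2), and since $0\notin q$, the map $\Theta_j$ is injective for large $j$. It is made of countably many pieces of the form $(x,y)\mapsto(x,h(y))$, where $h$ is a holonomy with derivative $e^{\ell+o(1)}$. Thus $\nu(\Theta_j(G_j))\to e^\ell$. This shows that $\ell\leq0$, and that $\Theta_j(G_j)$ meets $G_j$ for large $j$. From the second fact and (R1) we get
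\[
\br^{-1}\br'\in q\quad\text{for all }\br'\in q\cup\{0\}\text{ with }\br'\neq\br.
\]
Taking $\br'=0$ gives a point of $q$ with last coordinate $-\ell$. Hence $\ell=0$ at every point of $q$.

Finally, by \eqref{eq.cube} there is a point $\br=(s,t,0)\neq0$ in $q$. For small $r\neq0$ the point $\br'=a_r\br$ is in $q$ and differs from $\br$, and $\br^{-1}\br'$ lies in $(-1,1)^3$. This contradicts \eqref{eq.cube}.
\end{proof}

\section{The proofs of Theorems \ref{thm.B} and \ref{thm.C}}

Here we assume Theorem~\ref{thm.D}. We apply it to projectivized tensor bundles. On these, the derivative in the fiber direction and its inverse are bounded by a power of $|D\gamma(x)|$, so the fiber exponents vanish when $\lambda^+=0$.

\begin{proof}[Proof of Theorem \ref{thm.B}]
Suppose first that there is a measurable invariant metric $g$. We normalize it to have volume $\leb$. The derivative cocycle is then cohomologous to an orthogonal one, so it is subexponential and $\lambda^+=0$. Fix $r\geq3$ and apply Theorem~\ref{thm.D} to $\proj(\mathrm{Sym}^2T^*M)$. We find an invariant open set of full measure on which $g$ is a $C^r$ metric.

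Let $U$ be a connected component of this set. Its stabilizer in $\Gamma$ acts ergodically on it, and so has a dense orbit. The isometry group of a connected Riemannian manifold, complete or not, acts properly \cite[Chapter I, Section 4]{KN}. Since $U$ has finite volume, a small ball cannot have infinitely many disjoint translates, so the orbits of this group are compact. One of them is dense. Hence $U$ is a single compact orbit, and $U=M$ because $M$ is connected. As $r$ is arbitrary, (2) holds.

Now suppose that $\lambda^+=0$ and that there is no measurable invariant metric. By \eqref{eq.ip} and Lemma~\ref{l.furst} there is a measurable invariant web. Multiplying Pl\"ucker vectors embeds the bundle of sets of $l$ distinct $j$-planes as a locally closed submanifold of $\proj(\mathrm{Sym}^l\wedge^jTM)$. By Theorem~\ref{thm.D} the corresponding section is $C^r$ on an invariant open set of full measure. It takes values in that submanifold on an open subset of full measure, which gives (3).
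\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
Functions of one variable show that $f_1,\dots,f_k$ have a spectral gap. For unitary operators $U_i$ put $\mathcal L=\sum(I-U_i)^*(I-U_i)$. The hypothesis says that $\mathcal L^2\geq\kappa\mathcal L$ on $L^2(M\times M)$.

Give $TM$ its natural invariant volume. For $\varphi\in C_c(TM)$ and small $t>0$, define a function supported near the diagonal by $\varphi_t(x,\exp_x(tv))=t^{-d/2}\varphi(x,v)$. For each $\gamma$ we have $\langle\varphi_t\circ\gamma,\varphi_t\rangle\to\langle\varphi\circ D\gamma,\varphi\rangle$ as $t\to0$. Hence $\mathcal L^2\geq\kappa\mathcal L$ on $L^2(TM)$ as well.

Suppose that $\lambda^+=0$. We argue as Virtser does for matrices \cite{Vir}. If $L^2(TM)$ had no invariant vector, the averaging operator $P$ on it would have norm less than one, by \eqref{eq.lazy}. But for every $\epsilon>0$ the numbers
\[
\langle P^n\one_{\{\|v\|\leq e^{\epsilon n}\}},\one_{\{\|v\|\leq1\}}\rangle\leq C\|P\|^ne^{d\epsilon n/2}
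\]
stay bounded away from $0$. So there is an invariant vector $\varphi\neq0$. The measures $|\varphi(x,v)|^2dv$, normalized and projected to $\proj(T_xM)$, satisfy \eqref{eq.ip} and give zero mass to proper subspaces. Lemma~\ref{l.furst} and the last assertion of Theorem~\ref{thm.B} finish the proof.
\end{proof}

\section{The proof of Theorem \ref{thm.D}}

We use induction on $r$, for all bundles $Y$ at once. The case $r=1$ is Theorem~\ref{t.C1}. In particular, the tangent plane $u_1$ to the graph of $u$ is a measurable invariant section of the bundle $Y_1\to M$ of $d$-planes tangent to $Y$. The fiber of $Y_1$ is a closed manifold.

The exponents of a bounded cocycle with an invariant subbundle are those of the subbundle together with those of the quotient. So all the exponents on $TY$ along $u$ vanish. The derivative along the fibers of $Y_1\to Y$ and its inverse are bounded by a constant times $|D\gamma(u(x))|^2$. Hence the exponents along the fibers of $Y_1\to M$ vanish at $u_1$. By induction $u_1$ is $C^r$ on an invariant open set of full measure. Where this holds and $u$ is $C^1$, the section $u$ is $C^{r+1}$. \qed

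\section{Invariant sections are almost affine at most points}\label{s.most}

This section and the next prove Theorem~\ref{t.C1}. We use maximum norms, so balls are cubes, and $B$ is the unit ball of $\real^d$.

Choose countably many bundle charts of $Y$, with values in $\real^d\times\real^e$, in which $\nu$ is Lebesgue measure. Split $X$ into measurable pieces $X_i$ such that $u(X_i)$ lies in the $i$-th chart. We regard $X_i$ as a subset of $\real^d$, and $u|_{X_i}$ as a function with values in $\real^e$, extended by zero. For $x\in X_i$, the expression $u(x+v)$ refers to this function.

By the density theorem, the following hold for almost every $x$ as $\rho\to0$, locally in measure with respect to $v$: the point $x+\rho v$ lies in the piece of $x$, and $u(x+\rho v)\to u(x)$. Near $u(x)$, an element $\gamma$ has the form $(y,t)\mapsto(\gamma y,\Phi(y,t))$ with $\Phi$ of class $C^2$. The cocycle
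\[
A(\gamma,x)=(A_1,A_2)=\big(D\gamma(x),\,\partial_t\Phi(x,u(x))\big)\in\GL_d(\real)\times\GL_e(\real)
\]
is subexponential by hypothesis.

We compare $u$ with polynomials of degree less than $l$, for $l=1,2$. Put $m=1$ if $l=1$, and $m=d+1$ if $l=2$. For almost every $\bv=(v_1,\dots,v_m)\in(\real^d)^m$ there are unique numbers $c_i(\bv)$ such that $\pp(0)=\sum c_i(\bv)\pp(v_i)$ for all these polynomials $\pp$. The $c_i$ are invariant under $\GL_d(\real)$. Define
\[
\Lambda w(a,\bv)=w(a)-\sum_{i=1}^mc_i(\bv)\,w(a+v_i),\qquad\Lambda^l_\rho(x,\bv)=\Lambda u(x,\rho\bv).
\]
Suppose that $0,v_2,\dots,v_m$ are affinely independent, and let $\pp$ be the polynomial of degree less than $l$ that agrees with $w$ at these points. Then
\begin{equation}\label{eq.interp}
(w-\pp)(v_1)=-\Lambda w(0,\bv)/c_1(\bv).
\end{equation}
The factor $1/c_1$ is an affine function of $v_1$. It is uniformly bounded for $v_1$ bounded and $(v_2,\dots,v_m)$ in a compact set of such configurations.

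\begin{proposition}\label{p.most}
As $\rho\to0$, both $\rho^{-0.85}\Lambda^1_\rho$ and $\rho^{-1.6}\Lambda^2_\rho$ tend to $0$ in measure, on the product of $X$ with any bounded set.
\end{proposition}

Put $\sigma=0.9$ if $l=1$, and $\sigma=1.7$ if $l=2$. Let $\eta=1/(10m)$ and $\chi(t)=t/(1+t)$. Let $J(\rho,s)$ be the mean of $\chi(|\Lambda^l_\rho|/s)$ over $X\times B^m$. We treat $l=1$ first, and when $l=2$ we use the proposition for $l=1$.

\begin{lemma}\label{l.blowup}
Let $\rho_j\to0$, $s_j\geq\rho_j^\sigma$ and $J(\rho_j,s_j)\leq\eta$. Along a subsequence, $\Lambda^l_{\rho_j}/s_j$ converges locally in measure to a function $\Lambda_\infty(x,\bv)$ that is homogeneous of degree $l$ in $\bv$.
\end{lemma}

\begin{proof}
\emph{Step 1: the magnified pictures converge.}
Let $\cC$ be the space of measures on $(\real^d)^m\times\real^e$ whose first marginal is at most Lebesgue measure. It is compact and metrizable in the vague topology. A pair $(A_1,A_2)$ acts on it by push-forward followed by multiplication by $|\det A_1|^m$. Let $q_j(x)\in\cC$ be the lift of Lebesgue measure to the graph of $\Lambda^l_{\rho_j}(x,\cdot)/s_j$.

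Fix $\gamma$, and define $v'$ by $\gamma(x+\rho v)=\gamma x+\rho v'$. Then $v'=A_1v+O(\rho)$ in the $C^1$ sense, so $c_i(\bv')=c_i(\bv)+O(\rho)$. Put $\theta=\max_i|u(x+\rho v_i)-u(x)|$. Outside a set whose measure tends locally to $0$, Taylor's formula for $\Phi$ gives
\[
\Lambda^l_\rho(\gamma x,\bv')=A_2\Lambda^l_\rho(x,\bv)+O(\rho^l+\theta^2),
\]
with constants depending on $\gamma$, $x$ and $\bv$. If $l=1$ then $\theta=|\Lambda^1_\rho|$, and the error is $o(s_j+|\Lambda^1_{\rho_j}|)$ in measure. If $l=2$ then $\theta=o(\rho^{0.85})$, and the error is $o(s_j)$ in measure. In both cases \eqref{eq.almost} holds.

By Proposition~\ref{p.compact} we may assume that $q_j\to q$ in measure, with $q$ equivariant. Translations preserve Lebesgue measure and are continuous in measure. So, along a further subsequence, almost every $x$ satisfies
\begin{equation}\label{eq.nearby}
q_j(x)\to q(x),\qquad q_j(x+\rho_ja)\to q(x)\ \text{ locally in measure in }a\in\real^d.
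\end{equation}
Fix such a point and put $w_j(a)=u(x+\rho_ja)/s_j$. When $x+\rho_ja$ is in the piece of $x$, the measure $q_j(x+\rho_ja)$ is the one carried by the graph of $\Lambda w_j(a,\cdot)$.

\emph{Step 2: no mass escapes.}
Suppose that, for some $r>0$, the mass of $q(x)$ over $(rB)^m$ is at least $1-\eta$ times the full mass. We claim that there are polynomials $\pp_j$ of degree less than $l$ such that $w_j-\pp_j$ is tight on a ball around $0$.

By \eqref{eq.nearby} there is $R$ such that $|\Lambda w_j(a,\bv)|<R$ for a proportion at least $1-2\eta$ of the $\bv\in(rB)^m$. This holds for $a=0$ and large $j$, and also for all $a\in rB$ outside a set whose measure tends to $0$. Use it first for $a=0$. By Fubini's theorem and \eqref{eq.interp}, we find polynomials $\pp_j$ and sets $E_j\subset rB$ of proportion at least $1-4\eta$ on which $w_j-\pp_j$ is uniformly bounded.

Now let $a$ lie in a small ball around $0$. The proportion of $\bv$ for which some $a+v_i$ is not in $E_j$ is at most $5m\eta=1/2$. For a large constant $R'$, the proportion for which some $|c_i(\bv)|$ exceeds $R'$ is at most $1/5$. Since $2\eta\leq1/5$, every non-exceptional $a$ has a $\bv$ for which all the terms on the right of
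\begin{equation}\label{eq.prop}
(w_j-\pp_j)(a)=\Lambda w_j(a,\bv)+\sum_ic_i(\bv)(w_j-\pp_j)(a+v_i)
\end{equation}
are uniformly bounded. This proves the claim.

It follows that $\Lambda w_j$ is tight near $(0,0)$. By \eqref{eq.nearby}, the measure $q(x)$ then has full mass over a neighborhood of $\bv=0$. Now $1-\chi$ vanishes at infinity and $J(\rho_j,s_j)\leq\eta$, so the hypothesis of the claim holds with $r=1$ on a set of positive measure. Having full mass over some neighborhood of $0$ is an invariant property of $x$, and therefore it holds almost everywhere.

Thus, for almost every $x$, there is $r$ such that $q(x)$ has full mass over $(rB)^m$. The claim applies to $x$. Moreover, by \eqref{eq.nearby}, $\Lambda w_j$ is tight on the product of any bounded set with $(rB)^m$. By \eqref{eq.prop}, tightness of $w_j-\pp_j$ on a ball $tB$ implies tightness on $(t+r/2)B$. So $w_j-\pp_j$ is tight on every bounded set.

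\emph{Step 3: the limit is a polynomial.}
Along a subsequence depending on $x$, let $\zeta_a$ be the Young measure of $w_j-\pp_j$. For $a\in\real^d$ and $t\in\real^e$, let $q_{a,t}\in\cC$ be the distribution of
\[
\Big(\bv,\ t-\sum_ic_i(\bv)t_i\Big),
\]
where $\bv$ is distributed by Lebesgue measure and the $t_i$ are independent with laws $\zeta_{a+v_i}$. The variables $v_i$ are independent. Hence, if we replace each $t_i$ by $(w_j-\pp_j)(a+v_i)$, we get measures that converge to $q_{a,t}$, locally uniformly in $t$. By \eqref{eq.nearby} we conclude that $q_{a,t}=q(x)$ for almost every $a$ and $\zeta_a$-almost every $t$.

For fixed $a$, different values of $t$ give different measures $q_{a,t}$. So $\zeta_a$ is the Dirac mass at a point $w(a)$, and $q(x)$ is carried by the graph of $\Lambda w(a,\cdot)$ for almost every $a$. By \eqref{eq.interp}, the function $w(a+\cdot)-w(a'+\cdot)$ is a polynomial of degree less than $l$, for almost all $a$ and $a'$. A measurable function with this property agrees almost everywhere with a polynomial of degree at most $l$. Let $Q$ be its homogeneous part of degree $l$. Then $q(x)$ is the lift of Lebesgue measure to the graph of $\Lambda_\infty(x,\bv)=-\sum c_i(\bv)Q(v_i)$. Since $q_j(x)\to q(x)$, the lemma follows.
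\end{proof}

\begin{proof}[Proof of Proposition \ref{p.most}]
We claim that there is $\rho_*>0$ such that, for $\rho\leq\rho_*$ and $s\geq\rho^\sigma$,
\[
J(\rho,s)\leq\eta\quad\Longrightarrow\quad J(\rho/2,2^{-\sigma}s)\leq\eta.
\]
Otherwise apply Lemma~\ref{l.blowup} to a sequence of counterexamples. The mean of $\chi(|\Lambda_\infty|)$ is at most $\eta$. By homogeneity, $J(\rho_j/2,2^{-\sigma}s_j)$ tends to the mean of $\chi(2^{\sigma-l}|\Lambda_\infty|)$. This is less than $\eta$, because $\sigma<l$ and $\chi$ is strictly increasing. The claim follows.

Choose $s_*\geq\rho_*^\sigma$ so large that $J(\rho_*,s_*)\leq\eta$. Then $J(2^{-j}\rho_*,2^{-\sigma j}s_*)\leq\eta$ for all $j$. By the lemma, the sequence $2^{\sigma j}\Lambda^l_{2^{-j}\rho_*}$ is tight on the product of $X$ with any bounded set. Since $\Lambda^l_{t\rho}(x,\bv)=\Lambda^l_\rho(x,t\bv)$, the same is true of the family $\rho^{-\sigma}\Lambda^l_\rho$ for $\rho\leq\rho_*$.
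\end{proof}

\section{From most points to all points}\label{s.all}

The exceptional sets in Proposition~\ref{p.most} could a priori be dense. To get around them we zoom in on an arbitrary point. At each scale we apply an element of $\Gamma$, with little distortion, that carries the picture to a place where $u$ is almost affine.

\subsection{Choice of constants}
Fix a compact set $K$ of measure $a>0$ inside one piece $X_i$, such that $u|_K$ is continuous and $u(\gamma x)=\gamma u(x)$ for all $x\in K$ and all $\gamma$. From now on we work in the chart of this piece. The symbol $u(z)$ denotes the true fiber coordinate, and an inequality involving it includes the statement that $u(z)$ lies in the chart.

For a large integer $n$ put
\[
L=e^{\beta n/d},\qquad\Delta=L^{1/100},\qquad\delta=\tfrac1{10}(80\Delta L)^{-d},
\]
and let $G$ be the set of $y\in K$ with $\mu^n\{\gamma:|A(\gamma,y)|\leq\Delta\}\geq1-a/4$. We fix $n$ so large that
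\begin{equation}\label{eq.const}
\nu(G)\geq0.9a,\qquad16a^{-2}e^{-2\beta n}\leq0.3a\delta,\qquad2\Delta\leq L^{1/50},\qquad2\Delta/L\leq1/(8d).
\end{equation}
Then we take $\rho_0>0$ small, and put
\[
\rho_j=\rho_0L^{-j},\qquad r_j=\rho_{j+1}/(20\Delta).
\]
A subset of $B(x,\rho_j)$ of proportion $\delta$ has one tenth of the volume of a cube of side $r_j/2$.

A \emph{move} is a pair $(y,\gamma)$ with $y\in G$, $\gamma\in\supp\mu^n$, $\gamma y\in K$ and $|A(\gamma,y)|\leq\Delta$. Near $(\gamma y,u(\gamma y))$ write the action of $\gamma^{-1}$ as $(z,t)\mapsto(\gamma^{-1}z,\Psi(z,t))$. Only finitely many $\gamma$ occur, and $u(K)$ is compact. So the following hold on neighborhoods whose size does not depend on the move: the maps $\gamma^{\pm1}$ and $\Psi$ have uniformly bounded $C^2$ norms, $\gamma^{\pm1}$ is $2\Delta$-Lipschitz, and $\Psi$ is $2\Delta$-Lipschitz in $t$. For small $\rho_0$, everything below takes place in these neighborhoods.

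We call $x\in K$ \emph{$j$-flat} if $G$ has proportion at least $1-\delta$ in $B(x,\rho_j)$, and there is an affine map $\pp=\pp_{x,j}$ with rational coefficients such that
\begin{equation}\label{eq.flat}
\begin{aligned}
|\pp-u(x)|&\leq\rho_j^{0.8}&&\text{on }B(x,\rho_j),\\
|u-\pp|&\leq\rho_j^{3/2}&&\text{on a proportion at least $1-\delta$ of }B(x,\rho_j).
\end{aligned}
\end{equation}
By Proposition~\ref{p.most}, formula \eqref{eq.interp} and the density theorem, if $\rho_0$ is small then the set of $j$-flat points has measure at least $0.8a$ for every $j\geq0$.

\subsection{Moving to flat points}

\begin{lemma}\label{l.moves}
There are non-empty sets $D_j$ of $j$-flat points, for $j\geq0$, with the following property. For each $x\in D_j$ there is a finite list of moves $(y,\gamma)$, with $y\in B(x,3\rho_j/4)$ and $\gamma y\in D_{j+1}$, such that every cube of side $r_j$ that meets $B(x,\rho_j/2)$ contains one of the points $y$.
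\end{lemma}

\begin{proof}
For $D\subset K$, let $R(D)$ be the set of $y\in G$ that have a move with $\gamma y\in D$. It contains every $y\in G$ with $P^n\one_D(y)>a/4$. If $\nu(D)\geq a/2$, then \eqref{eq.mix} and \eqref{eq.const} give $\nu(G\setminus R(D))\leq0.3a\delta$.

Let $F_j(D)$ be the set of $j$-flat points $x$ such that $G\setminus R(D)$ has proportion at most $\delta$ in $B(x,\rho_j)$. The integral of this proportion over $x\in\real^d$ is $\nu(G\setminus R(D))$. So, by Markov's inequality, $\nu(D)\geq a/2$ implies $\nu(F_j(D))\geq a/2$.

The operators $F_j$ are monotone. They commute with decreasing intersections, because $\supp\mu^n$ is finite. Hence the sets
\[
D_j=\bigcap_{i\geq j}F_jF_{j+1}\cdots F_i(K)
\]
have measure at least $a/2$ and satisfy $D_j=F_j(D_{j+1})$. For $x\in D_j$, the complement of $R(D_{j+1})$ has proportion at most $2\delta$ in $B(x,\rho_j)$. So $R(D_{j+1})$ meets every cube of side $r_j/2$ in this ball. Take a grid of such cubes, and choose one move in each of its cubes contained in $B(x,3\rho_j/4)$.
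\end{proof}

Next we remove the exceptional set from \eqref{eq.flat}. The device of randomly shifted grids is borrowed from harmonic analysis \cite{NTV}.

\begin{lemma}\label{l.sup}
There is a constant $C_0$ such that, for every $j$ and every $x\in D_j$, we have $|u-\pp_{x,j}|\leq C_0\rho_j^{3/2}$ almost everywhere on $B(x,\rho_j/2)$.
\end{lemma}

\begin{proof}
Let $(y,\gamma)$ be in the list of $x$. Put $\pp=\pp_{x,j}$ and $\pp'=\pp_{\gamma y,j+1}$, and consider $\tilde\pp(z)=\Psi(\gamma z,\pp'(\gamma z))$ on $B(y,r_j)$. By Taylor's formula and \eqref{eq.flat}, $\tilde\pp$ differs from an affine map by $O(\rho_j^{1.6})$, which is at most $\rho_j^{3/2}$ if $\rho_0$ is small.

Since $\gamma$ preserves volume, on at least half of $B(y,r_j)$ the second inequality of \eqref{eq.flat} holds both for $\pp$ at $z$ and for $\pp'$ at $\gamma z$. At such points $|\tilde\pp-\pp|\leq2\Delta\rho_{j+1}^{3/2}+\rho_j^{3/2}\leq2\rho_j^{3/2}$. An affine map bounded on half of a cube is bounded on the whole cube, up to a constant factor. So $|\tilde\pp-\pp|\leq C_1\rho_j^{3/2}$ on $B(y,r_j)$, where $C_1\geq1$ depends only on $d$. Put $C_0=2C_1$. As $2\Delta L^{-3/2}\leq1/2$, for almost every $z\in B(y,r_j)$ we have
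\begin{equation}\label{eq.back}
|u(\gamma z)-\pp'(\gamma z)|\leq C_0\rho_{j+1}^{3/2}\quad\Longrightarrow\quad|u(z)-\pp(z)|\leq C_0\rho_j^{3/2}.
\end{equation}

Let $N$ be the set of points of the open ball $B(x,\rho_j/2)$ where the conclusion fails. For each $i\geq j$ take a grid of cubes of side $r_i$, translated by a uniform random vector, independently for different $i$. Given $z\in B(x,\rho_j/2)$, put $z_j=z$ and $x_j=x$. Inductively, let $Q_i$ be the cube of the $i$-th grid containing $z_i$, and let $(y,\gamma)$ be the first move in the list of $x_i$ with $y\in Q_i$. Put $x_{i+1}=\gamma y$ and $z_{i+1}=\gamma z_i$. Then $|z_{i+1}-x_{i+1}|\leq\rho_{i+1}/10$, so the process continues.

Let $\mathcal P_i$ be the finite partition of $B(x,\rho_j/2)$ according to the sequence $Q_j,\dots,Q_i$. These partitions increase, and their cells have diameter at most $(2\Delta)^{i-j}r_i$, which tends to $0$. On each cell, $z\mapsto z_i$ is given by one element of $\Gamma$. Call the cell \emph{full} if its image is all of $Q_i$. By \eqref{eq.back}, for almost every $z\in N$ the second inequality of \eqref{eq.flat} fails at $z_i$. So $N$ has proportion at most $1/10$ in every full cell. By the martingale convergence theorem, for each choice of grids and almost every $z\in N$, the cell of $z$ in $\mathcal P_i$ is full for only finitely many $i$.

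On the other hand, fix $z$ and take $i$ large. Pulling $Q_i$ back one step at a time, we see that the cell of $z$ is full provided that
\[
\dist(z_h,\partial Q_h)>(2\Delta/L)^{i-h}r_h\quad\text{for all }j\leq h<i.
\]
Given the earlier grids, the position of $z_h$ in $Q_h$ is uniform. So this condition fails with probability at most $\sum_{h<i}2d(2\Delta/L)^{i-h}\leq1/2$. Thus the cell of $z$ is full with probability at least $1/2$ for all large $i$. By Fubini's theorem and dominated convergence, $N$ has measure zero.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{t.C1}]
For $l=1,2$, let $\omega_l(j,r)$ be the supremum, over all $x\in D_j$ and all balls $B(z,r)\subset B(x,\rho_j/2)$, of the $L^\infty$ distance on $B(z,r)$ from $u$ to the polynomials of degree less than $l$. Below, $C$ denotes constants independent of $j$ and $r$. By Lemma~\ref{l.sup} and \eqref{eq.flat},
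\[
\omega_1(j,r)\leq Cr^{0.8}\quad\text{and}\quad\omega_2(j,r)\leq Cr^{3/2}\qquad\text{if }r\geq r_j.
\]
If $r<r_j$, take a move $(y,\gamma)$ in the list of $x$ with $|y-z|\leq r_j$. Then
\[
\gamma B(z,r)\subset B(\gamma z,2\Delta r)\subset B(\gamma y,\rho_{j+1}/2).
\]
On $B(z,r)$ we have $u(\cdot)=\Psi(\gamma\,\cdot,u(\gamma\,\cdot))$ almost everywhere. Taylor's formula gives
\begin{align*}
\omega_1(j,r)&\leq2\Delta\,\omega_1(j+1,2\Delta r)+Cr,\\
\omega_2(j,r)&\leq2\Delta\,\omega_2(j+1,2\Delta r)+C\big(r+\omega_1(j+1,2\Delta r)\big)^2.
\end{align*}
Start from $j=0$ and a small $r$, and iterate up to the first $i$ with $(2\Delta)^ir\geq r_i$. Then $L^i\leq C/r$, so $R=(2\Delta)^i\leq Cr^{-0.02}$ by \eqref{eq.const}. The first inequality gives, for all $j\leq i$,
\[
\omega_1(j,(2\Delta)^jr)\leq CR(Rr)^{0.8}+CR^2r\leq Cr^{0.76}.
\]
The second then gives
\[
\omega_2(0,r)\leq CR(Rr)^{3/2}+CRr^{1.52}\leq Cr^{1.4}.
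\]
Take $x\in D_0$. On every small ball of radius $r$ in $B(x,\rho_0/2)$, the function $u$ is within $Cr^{1.4}$ of an affine map. By Campanato's characterization of H\"older spaces \cite{Cam}, it agrees almost everywhere with a $C^{1+0.4}$ function on $B(x,\rho_0/4)$. The images of this open ball under $\Gamma$ form an invariant open set, which has full measure by ergodicity. On this set $u$ agrees almost everywhere with a $C^1$ section.
\end{proof}

\section{Further applications and questions}

\subsection{Factors and coboundaries}
Suppose that $f_1,\dots,f_k$ have a spectral gap and that $\lambda^+=0$. Theorem~\ref{thm.D} applies to every extension that acts isometrically on the fibers. So a measurable equivariant map from $M$ to a closed manifold on which $\Gamma$ acts by isometries is $C^r$ on an open set of full measure. The same holds for a measurable solution of the cohomological equation of a smooth cocycle with values in a compact Lie group.

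\subsection{Weaker hypotheses}
The spectral gap cannot be replaced by ergodicity, as the map $(x,y)\mapsto(x+\alpha,y+x)$ of the torus shows. A single diffeomorphism never has a spectral gap. For this reason our results do not answer the question of Obata and Poletti \cite{OP} on the $C^r$-density of their pinching condition. We also do not know whether Theorem~\ref{thm.A} holds when one only assumes that there are no non-trivial almost invariant sets.

\subsection{Higher dimension}
The example on $S^2\times\real/\integer$ is an extension of a random product of rotations. We expect this to be the general form of alternative (3) in Theorem~\ref{thm.B}.

\begin{conjecture}
A smooth conservative random product on a closed manifold, with a spectral gap and with $\lambda^+=0$, has an isometric factor of positive dimension.
\end{conjecture}

\end{document}
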